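\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The hard-core threshold on linear hypergraphs]
{The Hard-Core Threshold on Linear Hypergraphs via the Bochner--Bakry--Emery approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

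\begin{abstract}
We use a Bochner-type identity to bound the spectral gap of the Glauber dynamics for independent sets in $k$-uniform linear hypergraphs of maximum degree $\Delta$. For fixed $k\ge3$ and large $\Delta$, this locates the threshold for approximate counting at activity $(1+o(1))(e/\Delta)^{1/(k-1)}$. In contrast with the case of graphs, the threshold lies strictly inside the non-uniqueness region of the regular hypertree. For the uniform measure we show that the critical degree has order $2^k$, where the known upper and lower bounds differed by a factor of order $k^2$. We also extend the range of densities in which random triangle-free graphs can be sampled.
\end{abstract}

\maketitle

\section{Introduction}

For the hard-core model on graphs, the limit of efficient computation is a phase transition. On graphs of maximum degree $\Delta$ the partition function can be approximated in polynomial time when the activity is below the uniqueness threshold $\la_c(\Delta)\sim e/\Delta$ of the regular tree \cite{W}, and in that range the Glauber dynamics mixes rapidly \cite{ALO}. Above $\la_c(\Delta)$ approximation is hard \cite{Sly,SS}. It is natural to ask for the corresponding threshold on hypergraphs.

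Let $V$ be a set of $n$ vertices and $\cH$ a family of subsets of $V$, called edges. Throughout the paper we assume:
\begin{itemize}
\item[({\bf H})] Every edge has $k\ge3$ vertices, every vertex lies in at most $\Delta$ edges, and $\cH$ is {\em linear}, i.e.\ two edges share at most one vertex.
\end{itemize}
A set $\eta\subset V$ is {\em independent} if it contains no edge. On the family $\Omega$ of independent sets, the hard-core measure with activity $\la>0$ is
\[
\pi(\eta):=\frac{\la^{|\eta|}}{Z_\cH(\la)},\qquad Z_\cH(\la):=\sum_{\eta\in\Omega}\la^{|\eta|}.
\]
The problem is to decide for which $(k,\Delta,\la)$ there is an FPRAS for $Z_\cH(\la)$. This means a randomized algorithm which, with probability at least $3/4$, achieves relative error $\eps$ in time polynomial in $n$ and $1/\eps$.

Two regimes have received attention. For $\la=1$ and large $k$, Hermon, Sly and Zhang \cite{HSZ} proved rapid mixing when $\Delta\le c\,2^k/k^2$, and Qiu and Wang \cite{QW} proved hardness when $\Delta\ge5\cdot2^{k-1}+1$. The uniqueness threshold of the regular hypertree has order $2^k/k$ \cite{BGGGS}, in the middle of this gap. For fixed $k$ and large $\Delta$, the natural scale of the activity is $\Delta^{-1/(k-1)}$, see \cite{GMPST,JPPS}. If $\Delta\la^{k-1}\to\alpha$ and the occupation ratio of a vertex is written as $\la e^{-y}$, the recursion on the hypertree becomes $y\mapsto\alpha e^{-(k-1)y}$. Its fixed point loses stability at $\alpha=e/(k-1)$, and by analogy with graphs one might expect hardness to begin there.

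We show that it does not. For every fixed $k\ge3$ the computational threshold is
\begin{equation}\label{threshold}
\Delta\la^{k-1}=e+o(1),\qquad\Delta\to\infty,
\end{equation}
which is $k-1$ times the uniqueness threshold (Corollary \ref{sharp}). For $\la=1$ and $k\to\infty$, the critical degree lies between $(\frac12-o(1))2^k$ and $1.47\cdot2^k+1$.

The positive results come from a Poincar\'e inequality. Write $\eta+x$ and $\eta-x$ for $\eta\cup\{x\}$ and $\eta\setminus\{x\}$. We call $x$ {\em available} at $\eta$ if $x\notin\eta$ and $\eta+x\in\Omega$, and denote by $a_x(\eta)$ the indicator of this event. Set $\nabla_xf(\eta):=f(\eta+x)-f(\eta)$ if $x$ is available, and $\nabla_xf(\eta):=0$ otherwise. The Glauber dynamics has generator
\[
\cL=\sum_{x\in V}\cL_x,\qquad
\cL_xf(\eta):=\la\nabla_xf(\eta)+\one_{\{x\in\eta\}}\,[f(\eta-x)-f(\eta)].
\]
It is irreducible and reversible for $\pi$. Writing $\pi[f]$ for the mean of $f$, its Dirichlet form is
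\[
\cD(f):=-\pi[f\cL f]=\la\sum_x\pi\big[(\nabla_xf)^2\big].
\]
We say that the {\em Poincar\'e inequality} ({\bf PI}) holds with constant $\gamma$ if $\gamma\var_\pi(f)\le\cD(f)$ for all $f$.

Our starting point is the idea that Caputo, Dai Pra and Posta \cite{CDP} applied to the entropy, following work with Boudou \cite{BCDP} on the variance. One differentiates twice in time and observes that pairs of commuting moves contribute squares of second differences. In \cite{CDP} the nonnegative contribution of these pairs is discarded. Here that is not possible, because at atypical configurations the remaining terms are very negative. We keep the squares and use them to show that the gradient of a slowly relaxing function is carried by locally typical configurations. Only the quadratic form of the method is needed.

\section{The Bochner--Bakry--Emery approach to ({\bf PI})}

The first two derivatives of $\var_\pi(e^{t\cL}f)$ at $t=0$ are $-2\cD(f)$ and $4\pi[(\cL f)^2]$. The following standard criterion compares them.

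\begin{lemma}\label{crit}
{\rm({\bf PI})} holds with constant $\gamma$ if and only if $\gamma\cD(f)\le\pi[(\cL f)^2]$ for every $f$.
\end{lemma}

\begin{proof}
In an orthonormal eigenbasis, both statements say that every nonzero eigenvalue of $-\cL$ is at least $\gamma$.
\end{proof}

\begin{remark}\label{algo}
The discrete time Glauber dynamics resamples a uniformly chosen vertex. Its kernel $I+\cL/((1+\la)n)$ is an average of orthogonal projections. Under ({\bf PI}), its total variation distance from $\pi$ after $t$ steps from $\eta$ is therefore at most
\begin{equation}\label{mix}
\pi(\eta)^{-1/2}\exp\Big(-\frac{\gamma t}{(1+\la)n}\Big).
\end{equation}
For fixed $\la$ and $\gamma>0$ the mixing time is $O(n^2)$. Deleting a vertex $x$, together with the edges through it, preserves ({\bf H}) and multiplies the partition function by $\pi(x\notin\eta)\ge1/(1+\la)$. Estimating $n$ successive ratios by sampling gives an FPRAS in the usual way. Thus it suffices to prove ({\bf PI}) with a constant $\gamma>0$ depending only on $k,\Delta,\la$.
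\end{remark}

For $x\ne y$, let $a_{xy}(\eta)$ be the indicator that $x,y\notin\eta$ and $\eta+x+y\in\Omega$. On this event put
\[
\nabla_{xy}f(\eta):=f(\eta+x+y)-f(\eta+x)-f(\eta+y)+f(\eta).
\]
Sums over $x\neq y$ run over ordered pairs. The next lemma is the Bochner identity of \cite{BCDP,CDP} for our dynamics; see also \cite{KKO,GJMPPS} for processes of this type.

\begin{lemma}\label{bochner}
For every $f$,
\begin{equation}\label{boch}
\pi[(\cL f)^2]=(1+\la)\cD(f)+\cS(f)+\cC(f),
\end{equation}
where
\[
\cS(f):=\la^2\sum_{x\ne y}\pi\big[a_{xy}(\nabla_{xy}f)^2\big],\qquad
\cC(f):=\la^2\sum_{x\ne y}\pi\big[(a_xa_y-a_{xy})\nabla_xf\,\nabla_yf\big].
\]
\end{lemma}

\begin{proof}
Pairing $\eta$ with $\eta+x$ gives $\pi[(\cL_xf)^2]=(\la^2+\la)\pi[(\nabla_xf)^2]$. This accounts for the first term.

To compute $\pi[\cL_xf\,\cL_yf]$ for $x\ne y$, group the configurations according to their restriction $\eta$ to $V\setminus\{x,y\}$. Put $g=\nabla_xf(\eta)$ and $h=\nabla_yf(\eta)$. If $a_{xy}(\eta)=1$, put also $g'=\nab_xf(\eta+y)$ and $h'=\nabla_yf(\eta+x)$. The four configurations of the group contribute
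\[
\la^2\pi(\eta)\,(gh-gh'-g'h+g'h')=\la^2\pi(\eta)(\nabla_{xy}f(\eta))^2 .
\]
If $a_{xy}(\eta)=0$, the product $\cL_xf\,\cL_yf$ vanishes on the group except possibly at $\eta$, which contributes $\la^2\pi(\eta)gh$.
\end{proof}

Linearity allows us to split \eqref{boch} over the edges. For $E\in\cH$, let $\Omega_E$ be the set of configurations at which all vertices of $E$ are available. If $\zeta\in\Omega_E$, then $\zeta\cup\omega\in\Omega$ for every $\omega\subsetneq E$. Indeed, any other edge contained in $\zeta\cup E$ would be contained in $\zeta+u$ for a single $u\in E$. We may thus define $f_{E,\zeta}(\omega):=f(\zeta\cup\omega)$. For a function $\varphi$ on the proper subsets of $E$, set
\begin{align*}
\mathsf D(\varphi)&:=\sum_{x\in E}\ \sum_{\omega\subsetneq E-x}\la^{|\omega|+1}(\nabla_x\varphi(\omega))^2,\\
\mathsf S(\varphi)&:=\sum_{x\ne y\in E}\ \sum_{\omega\subsetneq E-x-y}\la^{|\omega|+2}(\nabla_{xy}\varphi(\omega))^2,\\
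\mathsf C(\varphi)&:=\la^k\sum_{x\ne y\in E}\nabla_x\varphi(E-x-y)\,\nabla_y\varphi(E-x-y).
\end{align*}
Up to a common normalization, these are $\cD,\cS,\cC$ for the hypergraph consisting of the single edge $E$.

\begin{proposition}\label{split}
With sums over $E\in\cH$ and $\zeta\in\Omega_E$,
\begin{gather*}
\sum_{E,\zeta}\pi(\zeta)\,\mathsf C(f_{E,\zeta})=\cC(f),\qquad
\sum_{E,\zeta}\pi(\zeta)\,\mathsf S(f_{E,\zeta})\le\cS(f),\\
\sum_{E,\zeta}\pi(\zeta)\,\mathsf D(f_{E,\zeta})\le\Delta\,\cD(f).
\end{gather*}
\end{proposition}

\begin{proof}
Suppose that $a_xa_y-a_{xy}=1$ at $\eta$. Then $\eta+x+y$ contains an edge, which must be the unique edge $E$ through $x$ and $y$. Hence $\eta=\zeta\cup(E-x-y)$ with $\zeta=\eta\setminus E$. For $u\in E$, the set $\zeta+u$ is contained in $\eta+x$ or in $\eta+y$, so $\zeta\in\Omega_E$. Conversely, $a_xa_y-a_{xy}=1$ at every configuration of this form. This proves the identity.

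A term of $\cS(f)$ indexed by $(x,y,\eta)$ occurs at most once in the second sum, since $x,y$ determine $E$ and $\zeta=\eta\setminus E$. A term of $\cD(f)$ indexed by $(x,\eta)$ occurs in the third sum at most once for each edge through $x$.
\end{proof}

\section{A first application: reduction to a single edge}

The simplest use of Proposition \ref{split} is to bound $\mathsf S+\mathsf C$ by means of the spectral gap of one edge. Reductions of this kind go back to Knabe \cite{Kn}; see also \cite{C}. Put
\[
p:=\frac{\la}{1+\la},\qquad q:=1-p,\qquad
\sigma:=\min\Big\{p,\frac{2\la}{k-1}\Big\},\qquad
\beta:=\frac{p^{k-1}}{1-\sigma}.
\]
We consider the condition
\begin{itemize}
\item[({\bf A})] $\Delta\ge1$ and $\Delta\beta<1$.
\end{itemize}

\begin{lemma}\label{one}
If $\beta<1$, a single edge satisfies {\rm({\bf PI})} with constant $(1+\la)(1-\beta)$.
\end{lemma}

\begin{proof}
Extend $\varphi$ to all subsets of $E$ by $\varphi(E):=\frac1k\sum_x\varphi(E-x)$. The numbers $v_x:=\varphi(E)-\varphi(E-x)$ then sum to zero. Let $\mu(\omega)=q^k\la^{|\omega|}$ be the product measure with parameter $p$. Denote by $\hat\varphi(T)$, $T\subset E$, the coefficients of $\varphi$ in the orthonormal basis $\prod_{x\in T}\big[(\one_{\{x\in\omega\}}-p)/\sqrt{pq}\,\big]$ of $L^2(\mu)$. Then
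\begin{equation}\label{fourier}
\sum_T|T|\,\hat\varphi(T)^2=q^{k+1}\mathsf D(\varphi)+R,\qquad R:=p^kq\sum_xv_x^2,
\end{equation}
and
\[
v_x=(pq)^{-1/2}\sum_{T\ni x}\hat\varphi(T)(q/p)^{(|T|-1)/2}.
\]
Choose a unit vector $\theta\in\R^E$ with zero sum such that $\theta\cdot v=|v|$, and write $\theta(T)=\sum_{x\in T}\theta_x$. Expanding the square shows that $\sum_{|T|=j+1}\theta(T)^2=\binom{k-2}{j}$. By the Cauchy--Schwarz inequality,
\begin{align*}
R&=p^{k-1}\Big(\sum_{T\ne\emptyset}\hat\varphi(T)(q/p)^{(|T|-1)/2}\theta(T)\Big)^2\\
&\le\Big(\sum_{j=0}^{k-2}\binom{k-2}{j}\frac{p^{k-1-j}q^j}{j+\beta}\Big)\sum_{T\ne\emptyset}(|T|-1+\beta)\,\hat\varphi(T)^2 .
\end{align*}
The first factor is $p\,\mathbb E[1/(B+\beta)]$, where $B$ is binomial with parameters $k-2$ and $q$. The value $B=0$ contributes $1-\sigma$. For $B\ge1$ we have $1/(B+\beta)\le\min\{1,2/(B+1)\}$, and $\mathbb E[1/(B+1)]\le1/((k-1)q)$. These values therefore contribute at most $\sigma$, and the factor is at most $1$. Now \eqref{fourier} yields
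\[
q^{k+1}\mathsf D(\varphi)\ge(1-\beta)\var_\mu(\varphi)
\ge(1-\beta)\,q^k\min_{c\in\R}\sum_{\omega\subsetneq E}\la^{|\omega|}(\varphi(\omega)-c)^2 .
\]
Since $1/q=1+\la$, this is the claim.
\end{proof}

By Lemmas \ref{crit} and \ref{bochner} for a single edge, Lemma \ref{one} says that $\mathsf S+\mathsf C\ge-(1+\la)\beta\,\mathsf D$. Proposition \ref{split} turns this into $\cS+\cC\ge-(1+\la)\Delta\beta\,\cD$. Inserting the last bound in \eqref{boch}, we obtain the following.

\begin{theorem}\label{t1}
Under {\rm({\bf H})} and {\rm({\bf A})}, inequality {\rm({\bf PI})} holds with $\gamma=(1+\la)(1-\Delta\beta)$.
\end{theorem}

\subsection{The uniform measure}\label{unif}
For $\la=1$, condition ({\bf A}) reads
\begin{equation}\label{unifbound}
\Delta<\max\Big\{\frac12,\ \frac{k-3}{k-1}\Big\}\,2^{k-1}.
\end{equation}
In this range the number of independent sets admits an FPRAS.

There is a simple reason why one can go beyond uniqueness. The vertices of an edge interact through the $k\times k$ matrix with zeros on the diagonal and ones elsewhere. The recursion on the hypertree is sensitive to its largest eigenvalue, $k-1$. A lower bound on \eqref{boch} involves only its smallest eigenvalue, $-1$.

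\section{Hypergraphs of large degree}

For fixed $k$ and small $\la$, Theorem \ref{t1} covers $\Delta\la^{k-1}<1-o(1)$. Its proof treats every edge as if all its vertices were available. Taking into account that many of them are blocked, we gain a factor $e$.

\begin{theorem}\label{t2}
For $k\ge3$ and $0<\alpha<e$ there exists $\la_0=\la_0(k,\alpha)>0$ with the following property. Assume {\rm({\bf H})} and
\begin{itemize}
\item[({\bf B})] $\la\le\la_0$ and $\Delta\la^{k-1}\le\alpha$.
\end{itemize}
Then {\rm({\bf PI})} holds with $\gamma=(e-\alpha)/(8k)$.
\end{theorem}

Since $\Delta$ serves only as an upper bound on the degrees, in this section we let it be the real number $\Delta=\alpha\la^{1-k}$. We assume $\la\le1$, and $C$ denotes constants depending only on $k$ and $\alpha$.

\subsection{Emptying the edges}
We first evaluate all the gradients in $\mathsf C$ at a common configuration. Define
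\[
\cM(f):=\la^k\sum_{E\in\cH}\pi\Big[\one_{\Omega_E}\sum_{x\ne y\in E}\nabla_xf\,\nabla_yf\Big].
\]

\begin{lemma}\label{empty}
For every $f$, $\ |\cC(f)-\cM(f)|\le C\sqrt\la\,\big(\cD(f)+\cS(f)\big)$.
\end{lemma}

\begin{proof}
Let $\varphi=f_{E,\zeta}$. Adding the vertices of $E-x-y$ one at a time, we write $r_{xy}:=\nabla_x\varphi(E-x-y)-\nabla_x\varphi(\emptyset)$ as a sum of $k-2$ second differences $\nabla_{xz}\varphi(\omega)$ with $|\omega|\le k-3$. Each of them has weight at least $\la^{k-1}$ in $\mathsf S(\varphi)$. Hence $\la^kr_{xy}^2\le k\la\,\mathsf S(\varphi)$. Using $2|rg|\le\sqrt\la\,g^2+r^2/\sqrt\la$, we find
\[
\Big|\mathsf C(\varphi)-\la^k\sum_{x\ne y}\nabla_x\varphi(\emptyset)\nabla_y\varphi(\emptyset)\Big|
\le C\sqrt\la\,\Big(\la^k\sum_x(\nabla_x\varphi(\emptyset))^2+\mathsf S(\varphi)\Big).
\]
Multiply by $\pi(\zeta)$ and sum over $E$ and $\zeta$. The first terms in the bracket add up to at most $\Delta\la^{k-1}\cD(f)=\alpha\cD(f)$, and Proposition \ref{split} takes care of the rest.
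\end{proof}

\subsection{Sharing the negative part}
The quadratic form in $\cM$ satisfies $\sum_{i\ne j}z_iz_j\ge-\sum_iz_i^2$. We need a weighted version of this bound. Let $h(t):=t/(1+t)$.

\begin{lemma}\label{matrix}
Let $d_1,\dots,d_k>0$ and $s_i:=\sum_{j\ne i}d_j$. For all $z\in\R^k$,
\[
\sum_{i\ne j}z_iz_j\ge-\sum_i\frac{h(s_i)}{h(d_i)}\,z_i^2 .
\]
\end{lemma}

\begin{proof}
With $t_i=h(s_i)/h(d_i)$, we must show that
\[
Q:=\Big(\sum_iz_i\Big)^2+\sum_i(t_i-1)z_i^2\ge0,\qquad\text{where}\quad t_i-1=\frac{s_i-d_i}{d_i(1+s_i)} .
\]
This is clear if $d_i\le s_i$ for all $i$. Suppose then that $d_1>s_1$. For $i\ge2$ we have $s_i\ge d_1$ and $d_i\le s_1$, so that
\[
\frac{s_i-d_i}{1+s_i}=1-\frac{1+d_i}{1+s_i}\ge\frac{d_1-s_1}{1+d_1}>0 .
\]
Let $w=\sum_{i\ge2}z_i$. By the Cauchy--Schwarz inequality,
\[
\sum_{i\ge2}(t_i-1)z_i^2\ge\frac{d_1-s_1}{1+d_1}\,\frac{w^2}{s_1}=\Big(\frac1{t_1}-1\Big)w^2 .
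\]
Therefore $Q\ge t_1z_1^2+2z_1w+w^2/t_1\ge0$.
\end{proof}

We choose the weights as functions of the configuration. For $x\in E$, put
\[
b_{E,x}:=\prod_{u\in E-x}a_u,\qquad
d_x:=\la^{k-1}\sum_{E\ni x}b_{E,x},\qquad
s_{E,x}:=\sum_{u\in E-x}d_u .
\]
Then $0\le d_x\le\alpha$, and $d_x>0$ on $\Omega_E$ for every $x\in E$. Define also
\[
Y_x:=\frac1\Delta\sum_{E\ni x}b_{E,x}\,e^{s_{E,x}},\qquad\kappa:=\frac{e-\alpha}{e^2k}.
\]

\begin{corollary}\label{weights}
For every $f$,
\[
\cM(f)\ge-(1-\kappa)\cD(f)-\la\sum_x\pi\big[(Y_x-1)_+(\nabla_xf)^2\big].
\]
\end{corollary}

\begin{proof}
Lemma \ref{matrix} gives $\cM(f)\ge-\la\sum_x\pi[W_x(\nabla_xf)^2]$, where
\[
W_x:=\frac{\la^{k-1}}{h(d_x)}\sum_{E\ni x}b_{E,x}\,h(s_{E,x})
\]
if $d_x>0$, and $W_x:=0$ otherwise. It suffices to check that $W_x\le1-\kappa+(Y_x-1)_+$ when $d_x>0$. Let $T_x:=\la^{k-1}\sum_{E\ni x}b_{E,x}s_{E,x}$. By concavity of $h$,
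\[
W_x\le\frac{d_x}{h(d_x)}\,h\Big(\frac{T_x}{d_x}\Big)=1-\frac{d_x}{d_x+T_x}\,(1-T_x).
\]
Since $T_x\le(k-1)\alpha d_x$, the ratio $d_x/(d_x+T_x)$ lies between $1/(ek)$ and $1$. Since $s\le e^{s-1}$, we have $T_x\le(\alpha/e)Y_x$, and thus $1-T_x\ge1-\alpha/e-(Y_x-1)_+$. These two facts give the required bound.
\end{proof}

\subsection{A Poisson estimate}
It remains to show that $Y_x$ rarely exceeds $1$ by much. The reason is that the number of edges blocking the vertices of $E-x$ is roughly Poisson with mean $s_{E,x}$, so that $b_{E,x}=1$ with probability about $e^{-s_{E,x}}$. We need this under the tilted measure $(\nabla_xf)^2\pi$, and it is the term $\cS(f)$ that controls the tilt.

Let $\Omega_x:=\{\eta:a_x(\eta)=1\}$. For $g:\Omega_x\to\R$, set
\[
\cD_x(g):=\la\sum_{w\ne x}\pi\big[a_{xw}(\eta)\,(g(\eta+w)-g(\eta))^2\big].
\]
With this notation,
\begin{equation}\label{hess}
\la\sum_x\cD_x(\nabla_xf)=\cS(f).
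\end{equation}

\begin{proposition}\label{poisson}
There is a function $\delta(\la)$, depending only on $k,\alpha$ and tending to $0$ as $\la\to0$, such that for every $x$ and every $g:\Omega_x\to\R$,
\[
\pi\big[a_xg^2(Y_x-1)_+\big]\le\delta(\la)\big(\pi[a_xg^2]+\cD_x(g)\big).
\]
\end{proposition}

\begin{proof}
Fix $x$ and normalize $g$ so that $\pi[a_xg^2]+\cD_x(g)=1$. Let $\nu:=g^2\pi$, a measure on $\Omega_x$ of mass at most $1$.

\smallskip\noindent
{\em Step 1: reduction to a recursion.} For $E\ni x$ define the family of {\em petals}
\[
\cP_E:=\{F-u:\ u\in E-x,\ u\in F\in\cH,\ F\ne E\}.
\]
By linearity, a petal $P\in\cP_E$ is disjoint from $E$, and it determines its edge $F$ and its {\em root} $u$. Petals with the same root are disjoint. Hence $|\cP_E|\le k\Delta$, and each vertex lies in at most $k$ members of $\cP_E$. We call $P$ available if all its vertices are. Put
\[
N_E:=\#\{P\in\cP_E:P\subset\eta\},\qquad
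m_E:=\la^{k-1}\#\{P\in\cP_E:P\text{ available}\}\le k\alpha,
\]
\[
Y:=\frac1\Delta\sum_{E\ni x}\one_{\{N_E=0\}}e^{m_E}\le C,\qquad\Phi:=(Y-1)_+ .
\]
If $b_{E,x}=1$ then $N_E=0$. Moreover $s_{E,x}\le m_E+k\la^{k-1}$. Therefore $Y_x\le Y+C\la$, and it suffices to prove that $\nu[\Phi]\to0$ uniformly in $\cH,x,g$.

For integers $j,\ell\ge0$ let
\[
I(j,\ell):=\frac1\Delta\sum_{E\ni x}\nu\big[\Phi\,m_E^\ell\,\one_{\{N_E=j\}}\big].
\]
We shall prove the following one-sided version of the Stein--Chen identity \cite{Chen}:
\begin{equation}\label{stein}
I(j,\ell+1)\le(j+1)\,I(j+1,\ell)+C_\ell\,\la^{1/4}.
\end{equation}
Iterating it gives $I(0,\ell)\le\ell!\,I(\ell,0)+C'_\ell\la^{1/4}$. Note that $\sum_\ell I(\ell,0)\le\nu[\Phi]$ and $I(0,\ell)\le C(k\alpha)^\ell$. Thus, for every $M$,
\[
\nu[\Phi^2]=\nu[\Phi Y]-\nu[\Phi]=\sum_{\ell\ge0}\frac{I(0,\ell)}{\ell!}-\nu[\Phi]
\le C''_M\la^{1/4}+C\sum_{\ell>M}\frac{(k\alpha)^\ell}{\ell!}.
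\]
Since $\nu[\Phi]^2\le\nu[\Phi^2]$, the proposition follows on letting first $\la\to0$ and then $M\to\infty$. We prove \eqref{stein} by inserting an available petal into the configuration.

\smallskip\noindent
{\em Step 2: spread weights.} Call a family $c=(c_v)_{v\in V}$ of nonnegative numbers {\em spread} if $\sum_vc_v\le3k^2$ and $\max_vc_v\le3k/\Delta$. Write $c(U)=\sum_{v\in U}c_v$. Let $\Gamma$ be the union of the disjoint sets $E-x$, $E\ni x$. The families
\[
c^0_v:=\Delta^{-1}\one_{\{v\in\Gamma\}},\qquad c^E_v:=\la^{k-1}\#\{P\in\cP_E:v\in P\}
\]
are spread. For $v\ne x$ we have
\[
\nu(v\in\eta)=\la\,\pi\big[a_{xv}\,g(\eta+v)^2\big]\le2\la+2\la\,\pi\big[a_{xv}(g(\eta+v)-g(\eta))^2\big].
\]
Hence every spread family satisfies
\begin{equation}\label{occ}
\nu[c(\eta)]\le C\la+C\Delta^{-1}\cD_x(g)\le C\la .
\end{equation}

Say that distinct vertices $v,w$ are {\em linked} in $\eta$, and write $v\sim w$, if some edge contains $v$, $w$ and a third vertex which belongs to $\eta$. For every fixed $w$ and every spread $c$,
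\begin{equation}\label{link}
\nu\Big[\sum_vc_v\one_{\{v\sim w\}}\Big]\le C\la .
\end{equation}
To see this, put $c'_z:=c(G-w)$ if $z\ne w$ and $G$ is an edge through $z$ and $w$, and $c'_z:=0$ in all other cases. By linearity $c'/k$ is well defined and spread. The sum in \eqref{link} is at most $c'(\eta)$, so \eqref{occ} applies.

For a petal $P=F-u$ define
\[
U=U(\eta,P):=F\cup\{v:\ v\sim w\text{ in }\eta\text{ for some }w\in P\}.
\]
By \eqref{link}, for each fixed $P$ and each spread $c$,
\begin{equation}\label{affected}
\nu[c(U)]\le C\la .
\end{equation}
The insertion of $P$ affects only the vertices of $U$, in the following sense:
\begin{equation}\label{unaffected}
\text{if }v\notin U\text{ and }v\in G\in\cH,\text{ then}\quad G-v\subset\eta\cup P\iff G-v\subset\eta .
\end{equation}
Indeed, $G\ne F$, so $G$ meets $P$ in at most one vertex $w$. If such a $w$ exists and $G-v\subset\eta\cup P$, then $G-v-w\subset\eta$. This set is nonempty because $k\ge3$. Hence $v\sim w$, contrary to $v\notin U$.

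\smallskip\noindent
{\em Step 3: most insertions change little.} Consider the triples $(\eta,E,P)$ with $\eta\in\Omega_x$, $E\ni x$, and $P\in\cP_E$ available at $\eta$. Give such a triple the weight $\pi(\eta)\la^{k-1}/\Delta$, and denote weighted sums over triples by $\langle\,\cdot\,\rangle$. Then $\langle g(\eta)^2\rangle\le k\alpha$, and
\begin{equation}\label{triples}
I(j,\ell+1)=\big\langle\big(g^2\Phi\,m_E^\ell\,\one_{\{N_E=j\}}\big)(\eta)\big\rangle .
\end{equation}
Call a triple {\em good} if
\begin{itemize}
\item[(i)] $E\cap\eta=\emptyset$;
\item[(ii)] no vertex of $E$ is linked in $\eta$ to a vertex of $P$;
\item[(iii)] $|U\cap\Gamma|\le\sqrt\la\,\Delta$.
\end{itemize}
The remaining triples satisfy
\begin{equation}\label{bad}
\big\langle g(\eta)^2\one_{\rm not\ good}\big\rangle\le C\sqrt\la .
\end{equation}
For (i), use \eqref{occ} with $c=c^0$. For (ii), use \eqref{link} with $c=c^E$, once for each $w\in E$. For (iii), use \eqref{affected} with $c=c^0$ and Markov's inequality.

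Take a good triple, with $P=F-u$, and put $\eta':=\eta\cup P$. We claim that
\begin{equation}\label{insert}
\eta'\in\Omega_x,\qquad N_E(\eta')=N_E(\eta)+1 .
\end{equation}
Since $P$ is available, an edge contained in $\eta'$ would contain two vertices of $P$, and would equal $F$. But $u\notin\eta'$ by (i), so $\eta'\in\Omega$. By (ii), the vertices of $E-u$ lie outside $U$. Thus \eqref{unaffected} shows that $x$ is still available, and that no petal with root different from $u$ is completed by the insertion. The other petals with root $u$ are disjoint from $P$. This proves \eqref{insert}.

Again by \eqref{unaffected}, for every $E'\ni x$ we have $|m_{E'}(\eta')-m_{E'}(\eta)|\le c^{E'}(U)$, and $N_{E'}(\eta')=N_{E'}(\eta)$ unless $E'-x$ meets $U$. Consequently
\[
|\Phi(\eta')-\Phi(\eta)|\le C\Big(c^0(U)+\frac1\Delta\sum_{E'\ni x}c^{E'}(U)\Big).
\]
Since $\Phi$ and $m_E$ are bounded, \eqref{affected} gives
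\begin{equation}\label{stable}
\big\langle\one_{\rm good}\,g(\eta)^2\,\big|(\Phi m_E^\ell)(\eta')-(\Phi m_E^\ell)(\eta)\big|\big\rangle\le C_\ell\la .
\end{equation}

\smallskip\noindent
{\em Step 4: the density changes little.} Fix an ordering $w_1,\dots,w_{k-1}$ of each petal, and put $\eta_i:=\eta\cup\{w_1,\dots,w_i\}$. Given $i$, $\xi$ and $w$, we bound the total weight of the good triples with $\eta_{i-1}=\xi$ and $w_i=w$. If there is one, then $a_{xw}(\xi)=1$ by \eqref{insert}.

Each of these triples has weight $\pi(\xi)\la^{k-i}/\Delta$. Each is determined by its root $u\in\Gamma$: the pair $u,x$ determines $E$, the pair $u,w$ determines $P$, and $\eta=\xi\setminus P$. For $i=1$ the total weight is therefore at most $k\la^{k-1}\pi(\xi)\le k\la^2\pi(\xi)$.

For $i\ge2$, the root is linked to $w$ in $\xi$, through the vertex $w_1$. Fix one of the triples in question. A vertex linked to $w$ in $\xi$ is either linked to $w$ in $\eta$ or belongs to $F$, so it lies in the set $U$ of this triple. By (iii) there are at most $\sqrt\la\,\Delta$ possible roots. As $i\le k-1$, the total weight is at most $\la^{3/2}\pi(\xi)$.

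In both cases
\[
\big\langle\one_{\rm good}(g(\eta_i)-g(\eta_{i-1}))^2\big\rangle\le k\sqrt\la\,\cD_x(g)\le k\sqrt\la .
\]
It follows that $\langle\one_{\rm good}(g(\eta')-g(\eta))^2\rangle\le C\sqrt\la$. By the Cauchy--Schwarz inequality and $\langle g(\eta)^2\rangle\le k\alpha$,
\begin{equation}\label{density}
\big\langle\one_{\rm good}\,|g(\eta')^2-g(\eta)^2|\big\rangle\le C\la^{1/4}.
\end{equation}

Combining \eqref{triples}--\eqref{density}, we get
\[
I(j,\ell+1)\le\big\langle\one_{\rm good}\big(g^2\Phi\,m_E^\ell\,\one_{\{N_E=j+1\}}\big)(\eta')\big\rangle+C_\ell\la^{1/4}.
\]
The weight of a good triple equals $\pi(\eta')/\Delta$, and a given pair $(\eta',E)$ arises from at most $N_E(\eta')=j+1$ triples. This proves \eqref{stein}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Apply Proposition \ref{poisson} to $g=\nabla_xf$, multiply by $\la$ and sum over $x$. By \eqref{hess} and Corollary \ref{weights},
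\[
\cM(f)\ge-(1-\kappa)\cD(f)-\delta(\la)\big(\cD(f)+\cS(f)\big).
\]
Set $\delta':=\delta(\la)+C\sqrt\la$, with $C$ as in Lemma \ref{empty}. That lemma and \eqref{boch} give
\[
\pi[(\cL f)^2]\ge(\kappa-\delta')\,\cD(f)+(1-\delta')\,\cS(f).
\]
Since $e^2<8$, for small $\la$ we have $\kappa-\delta'\ge(e-\alpha)/(8k)$ and $\delta'\le1$. Lemma \ref{crit} completes the proof.
\end{proof}

\subsection{Triangle-free graphs}
Let $V$ be the edge set of the complete graph on $N$ vertices, and let $\cH$ be the family of triangles. Then ({\bf H}) holds with $k=3$ and $\Delta=N-2$. For $\la=p/(1-p)$, the measure $\pi$ is the law of $G(N,p)$ conditioned to be triangle-free.

Suppose that $p\le c/\sqrt N$ with $c<\sqrt e$ fixed. For large $N$, Theorem \ref{t2} applies with any fixed $\alpha\in(c^2,e)$. Since $\log(1/\pi(\emptyset))\le\la\binom N2$, the bound \eqref{mix} shows that the dynamics started from the empty graph is within $o(1)$ of equilibrium after $O(N^{7/2})$ steps. Jenssen, Perkins, Potukuchi and Simkin \cite{JPPS} proved rapid mixing, with a better time bound, for $c<1/\sqrt2$, and slow mixing for large $c$. The uniqueness threshold of the hypertree corresponds to $c=\sqrt{e/2}$.

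\section{The computational threshold}

For the converse we use the theorem of Sly and Sun \cite{SS} on antiferromagnetic two-spin systems, in the following form. Fix $\Delta\ge3$ and rational numbers $\la>0$ and $0<\tau<1$. Let $t$ be the positive fixed point of
\[
\Psi(t):=\la\Big(1-\frac{\tau t}{1+t}\Big)^{\Delta-1},
\]
and suppose that $|\Psi'(t)|>1$, which is the condition for non-uniqueness on the $\Delta$-regular tree. Then, unless $\mathrm{NP}=\mathrm{RP}$, there is no FPRAS on $\Delta$-regular graphs $G$ for
\begin{equation}\label{twospin}
\sum_{\xi\subset V(G)}\la^{|\xi|}(1-\tau)^{\#\{\text{edges of }G\text{ inside }\xi\}} .
\end{equation}
Reductions from this problem to hypergraph independent sets appear in \cite{BGGGS,QW}. The argument below is of the same kind, with the constants made explicit. Let $y_\la$ be the solution of $y=1+\la e^{-y}$, and put
\[
\alpha_*(\la):=\frac{y_\la\,(\la+e^{y_\la})}{1+\la}.
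\]

\begin{proposition}\label{hard}
Fix integers $k,\Delta\ge3$ and a rational $\la>0$, and let $p=\la/(1+\la)$. If $(\Delta-1)p^{k-1}>\alpha_*(\la)$, then there is no FPRAS for $Z_\cH(\la)$ under {\rm({\bf H})}, unless $\mathrm{NP}=\mathrm{RP}$.
\end{proposition}

\begin{proof}
Given a $\Delta$-regular graph $G$ with $m$ edges, enlarge each edge by $k-2$ new vertices of its own. The resulting hypergraph satisfies ({\bf H}). Summing over the new vertices shows that $Z_\cH(\la)$ equals $(1+\la)^{(k-2)m}$ times \eqref{twospin}, with $\tau=p^{k-2}$.

Write the fixed point of $\Psi$ as $t=\la e^{-y}$, and let $\rho:=t/(1+t)=\la/(\la+e^y)$. Then $y=-(\Delta-1)\log(1-\tau\rho)$, so that
\begin{equation}\label{ybounds}
(\Delta-1)\tau\rho\le y\le\frac{(\Delta-1)\tau\rho}{1-\tau\rho}.
\end{equation}
The first inequality reads $(\Delta-1)p^{k-1}\le y(\la+e^y)/(1+\la)$. By our hypothesis this forces $y>y_\la$. The second inequality in \eqref{ybounds} now gives
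\[
|\Psi'(t)|=\frac{(\Delta-1)\tau\rho(1-\rho)}{1-\tau\rho}\ge\frac{y}{1+\la e^{-y}}>1 .\qedhere
\]
\end{proof}

We can now state \eqref{threshold} precisely.

\begin{corollary}\label{sharp}
For $k\ge3$ and $\eps\in(0,1)$ there exists $\Delta_0$ such that the following holds for all $\Delta\ge\Delta_0$ and all rational $\la\in(0,1]$, on the class of hypergraphs satisfying {\rm({\bf H})}.
\begin{itemize}
\item[(a)] If $\Delta\la^{k-1}\le e-\eps$, then {\rm({\bf PI})} holds with $\gamma=\eps/(8k)$, the Glauber dynamics mixes in $O(n^2)$ steps, and $Z_\cH(\la)$ admits an FPRAS.
\item[(b)] If $\Delta\la^{k-1}\ge e+\eps$, then $Z_\cH(\la)$ admits no FPRAS, unless $\mathrm{NP}=\mathrm{RP}$.
\end{itemize}
\end{corollary}

\begin{proof}
In case (a), $\la\le\la_0(k,e-\eps)$ once $\Delta$ is large, so Theorem \ref{t2} and Remark \ref{algo} apply.

For (b), note that $\alpha_*$ is bounded on $(0,1]$ and tends to $e$ at $0$. Choose $\la_1>0$ such that $(1+\la)^{k-1}\alpha_*(\la)\le e+\eps/2$ for $\la\le\la_1$. For such $\la$, the hypothesis of Proposition \ref{hard} holds as soon as $(1-1/\Delta)(e+\eps)>e+\eps/2$. For $\la\in[\la_1,1]$ it holds for all large $\Delta$, since $p$ is then bounded below.
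\end{proof}

We end by comparing these bounds with earlier work. At $\la=1$ one has $y_1=1.278\ldots$ and $\alpha_*(1)<2.94$, so counting is hard for $\Delta\ge1.47\cdot2^k+1$. Together with \eqref{unifbound}, this determines the critical degree within a factor $3$ for large $k$, in place of the factor of order $k^2$ left by \cite{HSZ,QW}. We do not determine the exact constant in this regime. Also, our mixing bound is $O(n^2)$, whereas \cite{HSZ} obtain $O(n\log n)$ in their smaller range. Linearity cannot be dropped, since for general hypergraphs the critical degree has order $2^{k/2}$ \cite{BGGGS,HSZ}. For fixed $k\ge3$, we know of no earlier determination of the asymptotic threshold.

As for the method, the fact that the smallest adjacency eigenvalue controls the spectral gap of the hard-core model on graphs is due to Chen, Chen, Chen, Yin and Zhang \cite{CCCYZ}, and was derived from the Bochner identity in \cite{GJMPPS}. There it gives rapid mixing beyond uniqueness on special graphs, such as random regular ones, while here the conclusion holds for every linear hypergraph. Bochner inequalities on local subgraphs have recently been used for colorings \cite{CL,LO}. The combination of local uniformity with weights suggested by the tree recursion has a precedent in the coupling argument of \cite{EHSVY} for graphs of large girth. Proposition \ref{poisson} needs no girth assumption, because for $k\ge3$ two vertices can be in conflict only if a third one is occupied.

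\end{document}
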